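\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\nr{\mathrm{nr}}
\def\et{\text{\'et}}
\def\CH{\mathrm{CH}}
\def\diag{\mathrm{diag}}

\begin{document}

\begin{center}
{\LARGE\bf Non-algebraic integral Hodge classes on intersections of four quadrics}
\footnote{Math. classification: 14C25, 14C30, 14J45, 14M10.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a smooth complete intersection of four quadrics in $\P^8$, defined over a number field, with a non-algebraic integral Hodge class of degree four. Equivalently, this Fano fourfold has non-zero third unramified cohomology. We deduce that the integral Hodge conjecture in codimension two holds for all smooth four-dimensional complete intersections of $c$ quadrics if and only if $c\le 3$. The proof extends a symbol over the total space of a web of quadrics, whose discriminant consists of a tetrahedron and a quintic symmetroid in special position.
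\end{abstract}

\section{Introduction}
\label{intro}
For a smooth complex projective variety $X$, let $Z^4(X)$ be the group of integral Hodge classes of degree four modulo the classes of algebraic cycles. The integral Hodge conjecture in codimension two is the statement $Z^4(X)=0$. It is false in general, by the examples of Atiyah and Hirzebruch \cite{AH} and of Koll\'ar \cite{Kol}, and it is a basic problem to find the varieties for which it holds. The problem is of special interest for Fano varieties, because $Z^4(X)$ is a birational invariant. Voisin proved the vanishing for uniruled threefolds \cite{V06} and for cubic fourfolds \cite{V07}, and Perry proved it for Gushel--Mukai fourfolds \cite{Per}. Colliot-Th\'el\`ene and Voisin \cite[\S 3]{CTV} showed that if $\CH_0(X)=\Z$, then the torsion of this group is computed by unramified cohomology:
\begin{equation}
\label{eqCTV}
H^3_\nr(X,\Z/n)\simeq Z^4(X)[n].
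\end{equation}
Together with the examples of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, this gave unirational counterexamples of dimension six. Schreieder \cite{Sch} later found unirational counterexamples of dimension four. All these unirational varieties are obtained by resolving singular quadric bundles. For smooth complete intersections of dimension at least five the Lefschetz hyperplane theorem gives $Z^4(X)=0$, so among smooth Fano complete intersections only the fourfolds are in question (see \cite[\S 5.3]{CT} for hypersurfaces).

Consider the smooth fourfolds $X\subseteq\P^{c+4}$ cut out by $c$ quadrics. They are Fano for $c\le 4$. For $c\le 2$ they are rational, so $Z^4(X)=0$. For $c=3$ they are birational to quadric surface bundles over $\P^2$ \cite{Bea,HPT2}, and $Z^4(X)=0$ by \cite[Corollaire 8.2]{CTV}. We settle the remaining Fano case.

\begin{thm}
\label{mainthm}
There is a smooth complete intersection of four quadrics $X\subseteq\P^8_\C$, defined over a number field, such that
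$$
H^3_\nr(X,\Z/2)\neq 0.
$$
In particular $X$ carries a Hodge class $\lambda\in H^4(X,\Z)$ which is not algebraic, while $2\lambda$ is algebraic.
\end{thm}

Further equations can be added freely, and this answers the question for every number of quadrics.

\begin{thm}
\label{thm2}
For all $r\ge 0$ and $e_1,\ldots,e_r\ge 2$ there is a smooth complete intersection fourfold $X$ of multidegree $(2,2,2,2,e_1,\ldots,e_r)$ with $Z^4(X)\neq 0$. Hence $Z^4(X)$ vanishes for every smooth four-dimensional complete intersection of $c$ quadrics if and only if $c\le 3$.
\end{thm}

The fourfolds of Theorem \ref{mainthm} are abelian covers of $\P^4$ branched along four quadrics. Let $M=x_0M_0+\cdots+x_3M_3$ be a symmetric $5\times 5$ matrix of linear forms on $\P^3$. Using coordinates $u=(u_0,\ldots,u_3)$ and $y=(y_0,\ldots,y_4)$ we define
$$
X_M:=\{u_i^2=y^tM_iy \ \text{ for } i=0,\ldots,3\}\subseteq\P^8.
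$$
The singular members of this web of quadrics are parametrized by the tetrahedron $\{x_0x_1x_2x_3=0\}$ and the quintic symmetroid $\{\det M=0\}$. We put
$$
x_4:=x_0+x_1+x_2+x_3,\qquad D:=\diag(x_0,x_1,x_2,x_3,x_4).
$$
Theorem \ref{mainthm} is the combination of a cohomological criterion and an existence statement.

\begin{thm}
\label{thm3}
Suppose that $M$ satisfies the following conditions.
\begin{itemize}
\item[(a)] $X_M$ is a smooth fourfold.
\item[(b)] For each $j=0,\ldots,3$ there are quadratic forms $A_{ij}$ on the plane $\{x_j=0\}$ such that
$$
\det M|_{x_j=0}=\sum_{0\le i\le 3,\ i\neq j}x_iA_{ij}^2\neq 0.
$$
\item[(c)] The coefficients of $M$ lie in a number field. They are integral at a prime $\mathfrak{p}$ of odd residue characteristic, and $M\equiv D \pmod{\mathfrak{p}}$.
\end{itemize}
Then $H^3_\nr(X_M,\Z/2)\neq 0$.
\end{thm}

\begin{thm}
\label{thm4}
There exists a matrix $M$ satisfying (a), (b) and (c).
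\end{thm}

Several ideas in the proof come from earlier work. Unramified classes were obtained from reducible discriminants in special position by Artin and Mumford \cite{AM}, by Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and by Hassett, Pirutka and Tschinkel \cite{HPT1}. We follow Schreieder \cite{Sch} in using the symbol of the coordinate functions, and in proving non-vanishing by degenerating to an isotropic quadric. Reduction modulo a prime was used to obtain examples over number fields by Hassett and Tschinkel and by Totaro \cite{Tot}.

Two points require a different argument here. First, we have no presentation of $X_M$ as a quadric bundle over $\P^3$. We work instead on the ten-dimensional total space of the web, and we place the symbol on a cycle of codimension three, using Rost's Chow groups with coefficients \cite{Rost}. Second, $X_M$ itself has to be smooth. Condition (b) imposes three conditions on each face of the tetrahedron, and we must solve the twelve of them simultaneously without creating singularities. Near $D$ these conditions separate to leading order, which reduces the problem to the construction of one smooth plane quintic.

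In \S\ref{sec2} we collect the facts we need on Chow groups with coefficients, and in \S\ref{sec3} we prove two vanishing results for quadrics. In \S\ref{sec4} we relate the unramified cohomology of $X_M$ to the total space of the web and extend the symbol over it. Its non-vanishing is shown in \S\ref{sec5}. The plane quintics are studied in \S\ref{sec6}, and in \S\ref{sec7} they are assembled into a symmetroid. The four theorems are deduced in \S\ref{sec8}.

\bigskip

\noindent\textbf{Conventions and notations.}
\begin{itemize}
\item All fields have characteristic different from $2$. We write $H^n(F):=H^n(F,\Z/2)$ for Galois cohomology, and $(a_1,\ldots,a_n)\in H^n(F)$ for the symbol of $a_1,\ldots,a_n\in F^\times$.
\item The web of quadrics defining $X_M$ is
$$
q_x(u,y):=\sum_{i=0}^3x_iu_i^2-y^tM(x)y.
$$
Its total space is $\cQ:=\{q_x(u,y)=0\}\subseteq\P^3\times\P^8$. The fiber over a scheme-theoretic point $b\in\P^3$ is denoted by $Q_b$.
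\item We put $K:=\C(\P^3)$ and write $Q_K$ for the generic fiber of $\cQ\rightarrow\P^3$.
\item The letter $h$ denotes the hyperplane class of a quadric.
\item The symbol we use is
$$
\gamma:=\left(\frac{x_1}{x_0},\frac{x_2}{x_0},\frac{x_3}{x_0}\right)\in H^3(K).
$$
\end{itemize}

\section{Chow groups with coefficients}
\label{sec2}
This section contains no new results. The references are \cite{Rost} and \cite{BO}.

\begin{dfn}
Let $Y$ be an equidimensional scheme of finite type over a field $F$, and let $Y^{(p)}$ be its set of points of codimension $p$. The residue maps form a complex
$$
\bigoplus_{z\in Y^{(p-1)}}H^{n+1}(\kappa(z))\xrightarrow{\partial}\bigoplus_{z\in Y^{(p)}}H^{n}(\kappa(z))\xrightarrow{\partial}\bigoplus_{z\in Y^{(p+1)}}H^{n-1}(\kappa(z)).
$$
We denote its middle term by $C^p(Y,n)$ and its cohomology by $A^p(Y,n)$.
\end{dfn}

Thus $A^p(Y,0)=\CH^p(Y)/2$, and $A^0(Y,n)=H^n_\nr(Y,\Z/2)$ when $Y$ is smooth and projective. The groups $A^p(Y,*)$ are modules over $H^*(F)$. We use the following properties.

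\begin{itemize}
\item[(P1)] Flat pull-backs and proper push-forwards are defined on the complexes. If $W\subseteq Y$ is closed of pure codimension $s$, there is an exact sequence
$$
A^{p-s}(W,n)\rightarrow A^p(Y,n)\rightarrow A^p(Y\setminus W,n)\rightarrow A^{p+1-s}(W,n-1).
$$
The same holds for an arbitrary closed subset when the groups are indexed by dimension.
\item[(P2)] Pull-back along an affine bundle is an isomorphism. If $E$ is a vector bundle of rank $r$ on $Y$, then $A^p(\P(E),n)\simeq\bigoplus_{i=0}^{r-1}A^{p-i}(Y,n)$.
\item[(P3)] Morphisms between smooth varieties induce $H^*(F)$-linear pull-backs, which extend those on Chow groups.
\item[(P4)] If $Y$ is smooth, the Bloch--Ogus spectral sequence gives an injection $A^1(Y,1)\hookrightarrow H^3_\et(Y,\Z/2)$. For $a\in F^\times$ and a divisor class $\delta$, it sends $(a)\cdot\delta$ to $(a)\cup c_1(\delta)$.
\item[(P5)] Let $R$ be a discrete valuation ring in which $2$ is invertible, and consider a smooth quadric over $R$, with generic fiber $Q$ and special fiber $\overline{Q}$. Multiplication by the symbol of a uniformizer, followed by the residue, defines a specialization map
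$$
A^p(Q,n)\rightarrow A^p(\overline{Q},n).
$$
For $a_1,\ldots,a_n\in R^\times$ it sends $(a_1,\ldots,a_n)\cdot h^p$ to $(\overline{a}_1,\ldots,\overline{a}_n)\cdot h^p$.
\end{itemize}

We apply (P5) only to excellent rings, some of them of mixed characteristic. The residue complexes are defined in this generality in \cite[\S 1]{Kato}.

\section{Quadrics over curves and surfaces}
\label{sec3}
Let $F$ be a field of transcendence degree $i$ over $\C$. Then $F$ has cohomological dimension at most $i$, and by the Tsen--Lang theorem every quadratic form over $F$ in more than $2^i$ variables is isotropic. We derive two consequences, which will remove the residues of our class.

\begin{lemma}
\label{lemcurves}
Let $F$ have transcendence degree at most $1$ over $\C$, and let $Q$ be a projective quadric over $F$, possibly singular. Then $A^p(Q,2)=0$ for all $p$.
\end{lemma}

\begin{proof}
We claim that the zero locus of any quadratic form $q$ over $F$ has a filtration by closed subsets whose strata are affine spaces over $F$ or over a quadratic extension of $F$. This is clear if $q=0$. If $q=vw+q'$ splits off a hyperbolic plane, then $\{v\neq 0\}$ is an affine space, and we apply induction on the number of variables to $\{v=0\}$. Otherwise the non-degenerate part of $q$ is anisotropic, so it has rank at most $2$. In this case the vertex is a projective space, and its complement is empty or an affine space over a quadratic extension. This proves the claim. Since $H^2(L)=0$ for every finite extension $L$ of $F$, the lemma follows from (P1) and (P2).
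\end{proof}

\begin{lemma}
\label{lemsurfaces}
Let $F$ have transcendence degree $2$ over $\C$. Let $Q\subseteq\P^8_F$ be a quadric of rank $8$, and let $d\in F^\times$ be the determinant of the non-degenerate part of its equation. Then
$$
(d)\cdot h^3=0\in A^3(Q,1).
$$
\end{lemma}

\begin{proof}
We may assume that $d$ is not a square. Since forms in five variables are isotropic, the equation of $Q$ can be written as $v_1w_1+v_2w_2+q'$, where $q'$ has rank $4$ and determinant $d$ modulo squares. Let $S\subseteq\P^3_F$ be the smooth quadric surface $\{q'=0\}$.

We first show that $(d)\cdot h=0$ in $A^1(S,1)$. The surface $\overline{S}:=S_{\overline{F}}$ has no odd cohomology, and $H^3(F)=0$. So the Hochschild--Serre spectral sequence and (P4) give injections
$$
A^1(S,1)\hookrightarrow H^3_\et(S,\Z/2)\hookrightarrow H^1\big(F,H^2_\et(\overline{S},\Z/2)\big).
$$
The Galois module $H^2_\et(\overline{S},\Z/2)$ is the permutation module on the two rulings, which are defined over $L:=F(\sqrt{d})$, and $h$ is the sum of the two rulings. By Shapiro's lemma the last group is $H^1(L)$, and the image of $(d)\cdot h$ is the restriction of $(d)$ to $L$. This is zero.

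Now consider the linear section $Q':=Q\cap\{v_1=v_2=0\}$. It is a cone of dimension $5$ over $S$ whose vertex is a plane. The vertex has codimension $3$ in $Q'$, so removing it does not change $A^1(Q',1)$, and its complement is an affine bundle over $S$. Hence $(d)\cdot h=0$ in $A^1(Q',1)$. The push-forward of this class to $Q$ is $(d)\cdot h^3$.
\end{proof}

\section{The total space of the web}
\label{sec4}
In this section $X=X_M$ is a smooth fourfold. Then no $q_x$ vanishes identically, so $\cQ\rightarrow\P^3$ is flat. The first statement is a form of the Cayley trick.

\begin{prop}
\label{propcayley}
There is a surjection $H^3_\nr(X,\Z/2)\rightarrow A^3(\cQ,3)$.
\end{prop}

\begin{proof}
Put $U:=\P^8\setminus X$. By (P1) and (P2) there is an exact sequence
$$
0=A^p(\P^8,3)\rightarrow A^p(U,3)\rightarrow A^{p-3}(X,2).
$$
The last group is zero for $p<3$. For $p=3$ it is the $2$-torsion of the Brauer group of $X$, which is zero because $H^2(X,\mathcal{O}_X)=0$ and $H^3(X,\Z)=0$. So $A^p(U,3)=0$ for $p\le 3$.

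The variety $\cQ$ contains $\P^3\times X$ in codimension $3$, and the complement $\cQ^\circ$ is the projectivization of a vector bundle of rank $3$ on $U$. By (P2) we get $A^3(\cQ^\circ,3)=0$. Therefore the push-forward
$$
H^3_\nr(X,\Z/2)\simeq A^0(\P^3\times X,3)\rightarrow A^3(\cQ,3)
$$
is surjective.
\end{proof}

\begin{prop}
\label{propextend}
If $M$ satisfies (a) and (b), then $\gamma\cdot h^3\in A^3(Q_K,3)$ is the restriction of a class in $A^3(\cQ,3)$.
\end{prop}

\begin{proof}
Let $b_j$ be the generic point of $\{x_j=0\}$. The symbol $\gamma$ has non-zero residues only at $b_0,\ldots,b_3$. If $\{j,k,l,m\}=\{0,1,2,3\}$, its residue at $b_j$ is
$$
\alpha_j=(s,t)\in H^2(\kappa(b_j)),\qquad s:=\frac{x_k}{x_m},\quad t:=\frac{x_l}{x_m}.
$$
Set $x_m=1$. By (b), the quadric $Q_{b_j}$ has rank $8$, and the determinant of its non-degenerate part is, modulo squares,
$$
d_j:=st\,(sA_{kj}^2+tA_{lj}^2+A_{mj}^2)=s(tA_{lj})^2+t(sA_{kj})^2-st(\sqrt{-1}A_{mj})^2.
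$$
The right hand side is the square of a pure quaternion in the quaternion algebra $(s,t)$. Choosing an invertible pure quaternion which anticommutes with it, we get $\alpha_j=(d_j,g_j)$ for some $g_j\in\kappa(b_j)^\times$. By Lemma \ref{lemsurfaces},
\begin{equation}
\label{eqresidue}
\alpha_j\cdot h^3=0\in A^3(Q_{b_j},2).
\end{equation}

Let $\Lambda\subseteq\P^8$ be a general linear subspace of dimension $5$. It lies in no quadric of the web, so $W:=\cQ\cap(\P^3\times\Lambda)$ is flat over $\P^3$. Pulling $\gamma$ back to $W$ and pushing it forward to $\cQ$, we obtain a cochain $\Gamma_0\in C^3(\cQ,3)$ which represents $\gamma\cdot h^3$ on $Q_K$. Its boundary is
$$
\partial\Gamma_0=\sum_{j=0}^3\alpha_j\cdot[W_{b_j}].
$$

Filter the complex of $\cQ$ by the codimension of the image of a point in $\P^3$. The graded pieces are the direct sums of the complexes of the fibers. By \eqref{eqresidue} we can subtract from $\Gamma_0$ a cochain lying over $b_0,\ldots,b_3$, so that the boundary of the resulting cochain $\Gamma_1$ lies over points of codimension at least $2$. Since $\partial\partial\Gamma_1=0$, the component of $\partial\Gamma_1$ over a point $b$ of codimension $2$ is a cocycle in $C^2(Q_b,2)$. It is a coboundary by Lemma \ref{lemcurves}. A second correction therefore gives a cochain $\Gamma_2$ whose boundary lies over closed points. Applying Lemma \ref{lemcurves} at these points, a third correction gives a cocycle. None of the corrections changes the restriction to $Q_K$.
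\end{proof}

\section{Specialization of the symbol}
\label{sec5}
We now show that the class extended in Proposition \ref{propextend} is not zero.

\begin{prop}
\label{propnonzero}
If $M$ satisfies (c), then $\gamma\cdot h^3\neq 0$ in $A^3(Q_K,3)$.
\end{prop}

\begin{proof}
Let $k$ be the number field in (c), and suppose that $\gamma\cdot h^3=0$. This relation already holds over $k'(\P^3)$ for some finitely generated extension $k'$ of $k$. Choose a chain of divisorial valuations, trivial on $k$, leading from $k'$ to a finite extension of $k$. Follow it by a valuation extending $\mathfrak{p}$, and call the final residue field $\kappa$. Each of these valuations extends to the function field of $\P^3$ as a Gauss valuation.

The functions $x_i/x_0$ are units at every step. So is the determinant of $q_x/x_0$, because $\det D\neq 0$ in $\kappa[x_0,\ldots,x_3]$. By (P5) we conclude that $\gamma\cdot h^3=0$ on the smooth quadric
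$$
\overline{Q}=\left\{\sum_{i=0}^3x_i(u_i^2-y_i^2)-x_4y_4^2=0\right\}\subseteq\P^8_{\kappa(\P^3)}.
$$
This quadric contains the three-dimensional linear space
$$
\{u_0=y_0,\ldots,u_3=y_3,\ y_4=0\}.
$$
Restricting to it by (P3) and pushing forward to the point, we get $\gamma=0$ in $H^3(\kappa(\P^3))$. This is impossible, since the iterated residue of $\gamma$ along $x_1$, $x_2$, $x_3$ is $1\in\Z/2$.
\end{proof}

\section{Plane quintics}
\label{sec6}
Here we study condition (b) on one face. In this section all forms are in the variables $x_1,x_2,x_3$, and $x_4=x_1+x_2+x_3$.

\begin{dfn}
Let $\cS$ be the subset of the space $\A^{21}$ of ternary quintics which consists of the forms
$$
x_1A_1^2+x_2A_2^2+x_3A_3^2,
$$
where $A_1,A_2,A_3$ are quadratic forms. For linear forms $N=(N_1,\ldots,N_4)$ and $m$ we put
$$
F_{N,m}:=x_1x_2x_3x_4\left(m-\sum_{k=1}^4\frac{N_k^2}{x_k}\right).
$$
\end{dfn}

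\begin{lemma}
\label{lemS}
The set $\cS$ is a closed irreducible cone of codimension $3$. If $m$ is a linear form and $x_1x_2x_3x_4m\in\cS$, then $m=0$.
\end{lemma}

\begin{proof}
The leading monomials of the non-zero terms $x_iA_i^2$ are distinct modulo squares, so $\sum x_iA_i^2=0$ only if $A_1=A_2=A_3=0$. The homogeneous map $\A^{18}\rightarrow\A^{21}$ defining $\cS$ is therefore finite. This gives the first claim.

Suppose that $x_1x_2x_3x_4m=\sum x_iA_i^2$. The same argument on the line $\{x_k=0\}$ shows that $x_k$ divides $A_i$ for $k\in\{1,2,3\}\setminus\{i\}$. Hence $x_4m$ is a linear combination of $x_2x_3$, $x_3x_1$ and $x_1x_2$. So it vanishes at the three coordinate points. As $x_4$ vanishes at none of them, $m=0$.
\end{proof}

\begin{lemma}
\label{lemexample}
There is a pair $(N,m)$ such that $F_{N,m}$ belongs to $\cS$ and defines a smooth curve.
\end{lemma}

\begin{proof}
Let $(\eta_1,\eta_2,\eta_3):=(1,2,3)$, and let $F_t:=\sum x_iA_i^2$ with
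\begin{align*}
A_1&:=\eta_1x_2x_3+tx_4(x_2-x_3),\\
A_2&:=\eta_2x_3x_1+tx_4(x_3-x_1),\\
A_3&:=\eta_3x_1x_2+tx_4(x_1-x_2).
\end{align*}
On the line $\{x_1=0\}$ we have $F_t=x_2x_3x_4(tx_4)^2$, and similarly on $\{x_2=0\}$ and $\{x_3=0\}$. On $\{x_4=0\}$ we have
$$
F_t=x_1x_2x_3(x_2x_3+4x_3x_1+9x_1x_2)=-x_1x_2x_3(2x_1-x_2)^2.
$$
Take $N_1=N_2=N_3:=\sqrt{-1}\,tx_4$ and $N_4:=2x_1-x_2$. Then $F_t-F_{N,0}$ vanishes on the four lines, so $F_t=F_{N,m}$ for some linear form $m$.

It remains to show that $\{F_t=0\}$ is smooth for small $t\neq 0$. The curve $\{F_0=0\}$ is the coordinate triangle together with a smooth conic through its vertices, so it is singular only at the vertices. Suppose that singular points of $\{F_t=0\}$ converge to a vertex along a sequence $t\rightarrow 0$ with $t\neq 0$. We will use only that the $\eta_i$ are non-zero, distinct and of sum $6$. By cyclic symmetry we may therefore assume that the vertex is $(1:0:0)$.

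In the chart $x_1=1$, the part of lowest degree of $F_t$ in the variables $(x_2,x_3,t)$ is the cubic
$$
x_2(\eta_2x_3-t)^2+x_3(\eta_3x_2+t)^2.
$$
Divide $(x_2,x_3,t)$ by its norm and pass to a convergent subsequence. At the limit, this cubic vanishes together with its derivatives in $x_2$ and $x_3$. For $t=0$ the cubic is $x_2x_3(\eta_3^2x_2+\eta_2^2x_3)$, which has no multiple factor, so the last coordinate of the limit is not zero. Thus, in the coordinates $v:=x_2/t$ and $w:=x_3/t$, our singular points converge to a singular point of the affine cubic
$$
G:=va^2+wb^2=0,\qquad a:=\eta_2w-1,\quad b:=\eta_3v+1.
$$

The derivatives of $G$ are $a^2+2\eta_3wb$ and $b^2+2\eta_2va$. At a singular point we therefore have either $a=b=0$ or $ab\neq 0$. In the second case
$$
w=-\frac{a^2}{2\eta_3b},\qquad v=-\frac{b^2}{2\eta_2a},
$$
and $G=0$ gives $\eta_2a+\eta_3b=0$. It follows that $\eta_2w=a/2$ and $\eta_3v=b/2$. So $a=-2$, $b=2$ and $\eta_2=\eta_3$, which is false. Hence the only singular point is $a=b=0$. It is a node, and $vw\neq 0$ there.

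Put $a_t:=A_2/t$, $b_t:=A_3/t$ and $c_t:=A_1/t^2$. These are polynomials in $(v,w,t)$, with $a_0=a$ and $b_0=b$. Since $\sum x_iA_i=6x_1x_2x_3$, we have
$$
t^{-3}F_t=va_t^2+wb_t^2+tc_t^2,\qquad c_t=6vw-va_t-wb_t.
$$
Near the node, the function $va_t^2+wb_t^2$ has a non-degenerate critical point at $a_t=b_t=0$, with critical value $0$. So $t^{-3}F_t$ has a unique critical point nearby, and its critical value is
$$
\frac{36\,t}{\eta_2^2\eta_3^2}+O(t^2).
$$
This is not zero for small $t\neq 0$, a contradiction.
\end{proof}

\begin{prop}
\label{propface}
For every $N$ there are only finitely many $m$ with $F_{N,m}\in\cS$. For $N$ in a dense Zariski open subset of $\A^{12}$, at least one of these $m$ gives a smooth curve $\{F_{N,m}=0\}$.
\end{prop}

\begin{proof}
Let $\Sigma\subseteq\A^{12}\times\A^3$ be the set of pairs $(N,m)$ with $F_{N,m}\in\cS$. By Lemma \ref{lemS} it is closed, and all its components have dimension at least $12$. It is invariant under $(N,m)\mapsto(\mu N,\mu^2m)$ for $\mu\in\C^\times$, and by the same lemma its only point with $N=0$ is the origin. Hence the projection $\Sigma\rightarrow\A^{12}$ is finite, and every component of $\Sigma$ maps onto $\A^{12}$. By Lemma \ref{lemexample}, the curve $\{F_{N,m}=0\}$ is smooth on a dense open subset of one of these components.
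\end{proof}

\section{Deformations of the diagonal matrix}
\label{sec7}
We return to $\P^3$ and impose condition (b) on the four faces at once. We start with a criterion for condition (a).

\begin{lemma}
\label{lemsmooth}
The scheme $X_M$ is a smooth fourfold if the following conditions hold.
\begin{itemize}
\item[(i)] $\det M$ does not vanish at the vertices of the coordinate tetrahedron.
\item[(ii)] $\det M$ has five distinct zeros on each edge.
\item[(iii)] $\det M$ defines a smooth curve on each face.
\item[(iv)] The four quadrics $\{y^tM_iy=0\}\subseteq\P^4$ meet transversally.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that the differentials of the four equations are dependent at $(u:y)\in X_M$. Then $y\neq 0$, and there is $x\neq 0$ with $M(x)y=0$ and $x_iu_i=0$ for $i=0,\ldots,3$. Let $I:=\{i\le 3: x_i\neq 0\}$. For $i\in I$ we get $y^tM_iy=u_i^2=0$. If $|I|=4$, this contradicts (iv). In any case the adjugate of $M(x)$ is a multiple of $yy^t$, so
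$$
\frac{\partial\det M}{\partial x_i}(x)=\mathrm{tr}\big(\mathrm{adj}(M(x))M_i\big)=0\quad\text{ for all }i\in I.
$$
If $|I|\le 3$, this contradicts (i), (ii) or (iii).
\end{proof}

Let $N=(N_{jk})_{0\le j,k\le 4}$ be a symmetric matrix of linear forms on $\P^3$ with zero diagonal. For $j=0,\ldots,3$ let $m_j$ be a linear form in the three coordinates other than $x_j$, and write $m=(m_0,\ldots,m_3)\in\A^{12}$. We consider the matrices
$$
M(\varepsilon,m):=D+\varepsilon N+\varepsilon^2\diag(m_0,m_1,m_2,m_3,0).
$$

\begin{prop}
\label{propcurve}
Let $N$ be general, with coefficients in $\overline{\Q}$. Then there is an irreducible curve $T\subseteq\A^1\times\A^{12}$ defined over $\overline{\Q}$ which meets $\{\varepsilon=0\}$ in a finite non-empty set, and such that $M(\varepsilon,m)$ satisfies (a) and (b) for all but finitely many $(\varepsilon,m)\in T$.
\end{prop}

\begin{proof}
Let $N^j$ be the restriction of $(N_{jk})_{k\neq j}$ to the face $\{x_j=0\}$, and let $\cS_j$ be the copy of $\cS$ on this face. Expanding the determinant along the $j$-th row and column gives
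$$
\det M(\varepsilon,m)|_{x_j=0}=\varepsilon^2\Phi_j(\varepsilon,m),\qquad \Phi_j(0,m)=F_{N^j,m_j},
$$
where $\Phi_j$ is a quintic depending polynomially on $(\varepsilon,m)$. The linear maps $N\mapsto N^j$ are surjective, so each $N^j$ is general. By Proposition \ref{propface} we can choose $m^0$ such that each $\Phi_j(0,m^0)$ lies in $\cS_j$ and defines a smooth curve.

Consider the closed set
$$
\{(\varepsilon,m)\in\A^{13}:\ \Phi_j(\varepsilon,m)\in\cS_j\text{ for }j=0,\ldots,3\}.
$$
By Lemma \ref{lemS} its components have dimension at least $13-12=1$. By Proposition \ref{propface} it meets $\{\varepsilon=0\}$ in a finite set. So a component $T$ through $(0,m^0)$ is a curve on which $\varepsilon$ is not constant. It is defined over $\overline{\Q}$.

We check the conditions of Lemma \ref{lemsmooth} for $(\varepsilon,m)$ close to $(0,m^0)$ with $\varepsilon\neq 0$. They are Zariski open, so they will then hold at all but finitely many points of $T$. At those points (b) follows from (iii) and the definition of $T$.

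Condition (iii) holds by the choice of $m^0$. Condition (iv) holds for $D$, whose quadrics $y_i^2+y_4^2$ meet in sixteen distinct points, and so it holds near $D$. For (i), consider the vertex $x_j=x_k=x_l=0$, with the remaining coordinate equal to $1$. There
$$
\det M(\varepsilon,m)=2\varepsilon^3N_{jk}N_{kl}N_{lj}+O(\varepsilon^4),
$$
and the leading coefficient is not zero because $N$ is general.

For (ii), consider the edge $\{x_j=x_k=0\}$ and let $J:=\{0,\ldots,4\}\setminus\{j,k\}$. On this edge
$$
\varepsilon^{-2}\det M(\varepsilon,m)=-N_{jk}^2\prod_{l\in J}x_l+O(\varepsilon).
$$
The three forms $x_l$ with $l\in J$ have distinct zeros on the edge, and the zero $\xi$ of $N_{jk}$ is different from these. So we only have to show that the double zero at $\xi$ splits. Near $\xi$ the $J\times J$ block of $M(\varepsilon,m)$ is invertible, and its Schur complement has the form
$$
\begin{pmatrix}\varepsilon^2\sigma_j&\varepsilon\nu\\ \varepsilon\nu&\varepsilon^2\sigma_k\end{pmatrix}.
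$$
Here $\nu$, $\sigma_j$ and $\sigma_k$ are holomorphic in the point of the edge and in $(\varepsilon,m)$. At $(\varepsilon,m)=(0,m^0)$ we have $\nu=N_{jk}$, and $\sigma_j$ is the restriction to the edge of
$$
s_j:=m_j^0-\sum_{l\in J}\frac{N_{jl}^2}{x_l}.
$$
In the face $\{x_j=0\}$, the curve $\{\Phi_j(0,m^0)=0\}$ is given near $\xi$ by $x_ks_j=N_{jk}^2$. It is smooth at $\xi$, so $s_j(\xi)\neq 0$. In the same way $\sigma_k$ does not vanish at $\xi$. The zeros of the determinant near $\xi$ are thus the solutions of
$$
\nu=\pm\varepsilon\sqrt{\sigma_j\sigma_k}.
$$
As $\nu$ is a local coordinate on the edge, each sign gives one solution, and the two are distinct for $\varepsilon\neq 0$.
\end{proof}

\section{Proof of the main theorems}
\label{sec8}

\noindent\textbf{Proof of Theorem \ref{thm3}.} By Propositions \ref{propextend} and \ref{propnonzero} there is a class in $A^3(\cQ,3)$ whose restriction to $Q_K$ is not zero. Hence $A^3(\cQ,3)\neq 0$, and $H^3_\nr(X_M,\Z/2)\neq 0$ by Proposition \ref{propcayley}. \hfill$\blacksquare$

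\bigskip

\noindent\textbf{Proof of Theorem \ref{thm4}.} Take $N$ and $T$ as in Proposition \ref{propcurve}, and a point $(0,m^0)\in T(\overline{\Q})$. Choose an odd prime $p$ and a $p$-adic absolute value on $\overline{\Q}$ for which the coefficients of $N$ and $m^0$ are integral. An algebraic curve over an algebraically closed field with a non-trivial absolute value has no isolated points. So there are infinitely many $(\varepsilon,m)\in T(\overline{\Q})$ with $|\varepsilon|_p<1$ and $|m-m^0|_p<1$. For all of them $M(\varepsilon,m)$ satisfies (c), and for all but finitely many it also satisfies (a) and (b). \hfill$\blacksquare$

\bigskip

\noindent\textbf{Proof of Theorem \ref{mainthm}.} Let $X=X_M$, with $M$ given by Theorem \ref{thm4}. Then $H^3_\nr(X,\Z/2)\neq 0$ by Theorem \ref{thm3}. Since $K_X=\mathcal{O}_X(-1)$, the variety $X$ is Fano, hence rationally connected, and $\CH_0(X)=\Z$. By \eqref{eqCTV} the group $Z^4(X)$ has an element of order $2$. \hfill$\blacksquare$

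\bigskip

\noindent\textbf{Proof of Theorem \ref{thm2}.} The vanishing for $c\le 3$ was recalled in \S\ref{intro}. For the first statement we use induction on $r$, starting from Theorem \ref{mainthm}.

Let $Y\subseteq\P^n$ be a smooth complete intersection fourfold with a non-algebraic Hodge class $\lambda\in H^4(Y,\Z)$, and let $e\ge 2$. Choose a linear form $L$ and a form $G$ of degree $e$ which cut out smooth divisors on $Y$, and put $H:=Y\cap\{L=0\}$. Let $Y_t\subseteq\P^{n+1}$ be defined by the equations of $Y$ and
$$
z^e=L^e+tG.
$$
For all but finitely many $t\in\C$ this is a smooth complete intersection fourfold, and the pull-back $\lambda_t$ of $\lambda$ to it is a Hodge class. Suppose that all these $\lambda_t$ are algebraic.

The relative Hilbert scheme has countably many components, each proper over $\A^1$. So there are a finite cover $B\rightarrow\A^1$ by a smooth curve and a cycle $\mathcal{Z}$ of codimension two on the pulled-back family whose class on a general fiber is $\lambda_t$. The open subset $\mathcal{U}:=\{z\neq 0\}$ of this family is smooth over $B$. Let $\theta\in H^4(\mathcal{U},\Z)$ be the difference between $[\mathcal{Z}]$ and the pull-back of $\lambda$. It vanishes on the general fiber.

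A fiber of $\mathcal{U}$ over $t=0$ is a disjoint union of $e$ copies of $Y\setminus H$. It retracts by deformation onto a compact subset, and this subset can be moved into the nearby fibers because $\mathcal{U}\rightarrow B$ is a submersion. So $\theta$ vanishes on this fiber too, and $\lambda|_{Y\setminus H}$ is algebraic. It follows that $\lambda$ differs from an algebraic class by an element in the image of the Gysin map $H^2(H,\Z)\rightarrow H^4(Y,\Z)$. By the Lefschetz hyperplane theorem $H^2(H,\Z)$ is generated by the hyperplane class. Hence $\lambda$ is algebraic, a contradiction. \hfill$\blacksquare$

\end{document}
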